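\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\cpc}{Cap}
\DeclareMathOperator{\rk}{rank}

\title{Counting Matroid Bases Deterministically via\\ Capacity and the Greedy Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Capacity bounds for log-concave polynomials lead to deterministic algorithms which count the bases of a matroid up to an exponential factor. Azar, Broder and Frieze showed in 1994 that a factor $2^{\Omega(n/\log^2 n)}$ is unavoidable for matroids on $n$ elements given by an independence oracle. In this paper we show that the base of the exponential can be taken arbitrarily close to $1$. For every $\eps>0$ we give a deterministic polynomial-time $(1+\eps)^n$-approximation of the weighted number of common bases of two arbitrary matroids. We then use it to approximate the logarithm of the number of bases of any matroid within a factor $1+\eps$, where the previous factor was $2$. The proof combines a capacity bound, a modified log-Sobolev inequality, and a pseudorandom generator for computations which call the greedy algorithm a bounded number of times.
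\end{abstract}

\section{Introduction}

Many counting problems ask for one coefficient of a polynomial whose zeros or convexity properties are well understood. Gurvits' capacity method \cite{Gur08,Gur09} compares such a coefficient with the value of a convex program. This has two uses. When the program can be solved by hand, one obtains inequalities such as the Van der Waerden and Schrijver bounds. When it can be solved by a computer, one obtains a deterministic approximation algorithm.

Gurvits and Leake \cite{GL} determined how much capacity can be lost under a real stability preserver, and they asked what can be done for wider classes of polynomials. The main examples beyond real stability come from matroids. Here Anari, Oveis~Gharan and Vinzant \cite{AOV} obtained approximation algorithms which lose a constant factor for each element of a basis. Some loss of this kind is inherent in their convex program. Our goal is to decide whether it is inherent in deterministic computation.

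\subsection{Prior Results}

Throughout, a matroid on $[n]$ is given by an oracle which tests independence. For matroids $M_1,M_2$ of rank $r$ and non-negative rational weights $\lambda_1,\dots,\lambda_n$, let
\[
 W:=\sum_{B\text{ a basis of }M_1\text{ and }M_2}\ \prod_{e\in B}\lambda_e .
\]
Taking $M_1=M_2$ and $\lambda=\one$ gives the number of bases of one matroid. To our knowledge, the following are the best upper and lower bounds for deterministic algorithms.

\begin{theorem}[Anari--Oveis~Gharan--Vinzant \cite{AOV}]\label{aov}
In deterministic polynomial time one can approximate $W$ within a factor $2^{O(r)}$. For a single matroid with $N$ bases, one can also compute $\hat N$ with $N\le \hat N\le N^2$.
\end{theorem}

\begin{theorem}[Azar--Broder--Frieze \cite{ABF}]\label{abf}
A deterministic algorithm which approximates the number of bases with polynomially many queries has approximation ratio $2^{\Omega(n/\log^2 n)}$.
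\end{theorem}

Randomness changes the problem completely. There is a fully polynomial randomized approximation scheme for one matroid \cite{ALOV}, and one was found recently for two \cite{CL,OAI}. By Theorem \ref{abf}, these schemes cannot be derandomized.

For the permanent of an $r\times r$ non-negative matrix, Dong and Jain \cite{DJ} recently achieved the factor $(1+\eps)^r$ deterministically, and Kudria, Luo and Majid \cite{KLM} achieved $\ee^{o(r)}$. The argument in \cite{DJ} uses the location of the zeros of the matching polynomial, so that small matchings determine the answer. This has no analogue for general matroids, in which all small sets may be independent.

\subsection{Our Results}

Our main result is that no fixed exponential loss is necessary.

\begin{theorem}[= Theorem \ref{main}]
For every $\eps>0$ there is a deterministic polynomial-time algorithm which, given $M_1$, $M_2$ and $\lambda$, computes $\hat W$ such that
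\[
 W\le \hat W\le (1+\eps)^n\,W.
\]
\end{theorem}

The degree of the polynomial depends on $\eps$, and by Theorem \ref{abf} the exponent $n$ cannot be replaced by $o(n/\log^2 n)$. When $r$ is much smaller than $n$, Theorem \ref{aov} gives a better factor. However, the two methods can be combined, and the result improves the bound $N^2$ for matroids of every rank.

\begin{theorem}[= Theorem \ref{ptas}]
For every $\eps>0$ there is a deterministic polynomial-time algorithm which, given a matroid with $N$ bases, computes $\hat N$ such that
\[
 N^{1-\eps}\le \hat N\le N^{1+\eps}.
\]
\end{theorem}

We also approximate the number of forests of any graph with vertex set $V$ within a factor $(1+\eps)^{|V|}$ (Corollary \ref{forests}).

The proof has three steps. First, we replace $W$ by the partition function of a spin system whose energy is computed by the greedy algorithm. A capacity bound shows that little is lost after optimizing over external fields. Second, we sample from this system, up to an error which is small per element, with a number of greedy computations that does not depend on $n$. Third, we show that any computation of this form can be run on polynomially many explicit seeds in place of random bits.

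Several of the ingredients have precedents. Relaxing the constraints and then balancing the relaxation by a convex program is also the starting point of \cite{CL} and \cite{DJ}. Barvinok and Samorodnitsky \cite{BS} estimated counts by optimizing random weights. Our log-Sobolev inequality is proved with the localization method of Chen and Eldan \cite{CE}. Our seeds come from Gaussian rounding of nearly orthogonal vectors in logarithmic dimension, a construction which Adamczyk, Ueltzen and Vondr\'ak \cite{AUV} used for submodular maximization. We need these seeds to fool an adaptive sequence of greedy computations, whose value is not a submodular function of the seed. For this we use Friedgut's junta theorem \cite{Fri}.

The paper is organized as follows. In \S\ref{prelim} we collect facts about the greedy algorithm and Lorentzian polynomials. In \S\ref{apps} we state our sampling theorem and derive the counting results from it. In \S\ref{ineq} we analyze a randomized sampler, and in \S\ref{derand} we derandomize it.

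\section{Preliminaries}\label{prelim}

\subsection{Notation}

We identify sets with their indicator vectors, and write $z^S:=\prod_{e\in S}z_e$ and $s_+:=\max(s,0)$. A multiset is identified with the uniform distribution on it. Logarithms are natural. The \emph{capacity} of a polynomial $P$ with non-negative coefficients is
\[
 \cpc(P):=\inf_{z>0}\frac{P(z_1,\dots,z_n)}{z_1\cdots z_n}.
\]
For probability measures on a finite set, $D(\nu\|\mu)$ denotes relative entropy. We often use the variational inequality
\begin{equation}\label{var}
 \E_\nu F\le D(\nu\|\mu)+\log \E_\mu \ee^{F}.
\end{equation}
For $s,t>0$ we put $\Psi(s,t):=s\log(s/t)-s+t$ and $\Phi(s,t):=(s-t)\log(s/t)$. Then $0\le\Psi\le\Phi$ and $\Psi(s,t)\le (s-t)^2/t$.

\subsection{The Greedy Algorithm}

Let $M$ be a matroid of rank $r$ on $[n]$, and let $p\in\R^n$. We write $\rho(p)$ for the maximum of $p\cdot B$ over bases $B$. We write $G(p)$ for the maximizer found by the greedy algorithm, with ties broken by index. The \emph{threshold} of an element $e$ is
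\[
 t_e(p):=\max_{\text{circuits }Z\ni e}\ \min_{f\in Z\setminus e}p_f\ \in[-\infty,\infty].
\]

\begin{fact}\label{greedy}
The following hold.
\begin{enumerate}
\item The function $\rho$ is convex and submodular on $\R^n$, the vector $G(p)$ is a subgradient at $p$, and $\rho(p+s\one)=\rho(p)+rs$.
\item The threshold $t_e(p)$ is nondecreasing in $p$ and does not depend on $p_e$. It moves by at most $s$ if every coordinate of $p$ does.
\item We have $e\in G(p)$ if $p_e>t_e(p)$, and $e\notin G(p)$ if $p_e<t_e(p)$.
\item Changing one coordinate of $p$ changes at most two coordinates of $G(p)$.
\end{enumerate}
\end{fact}

These are standard. Submodularity follows from $\rho(p)=\int_0^\infty \rk\{e:p_e\ge s\}\,ds$ for $p\ge0$. For (4), note that as $p_e$ increases the greedy basis changes at most once, by a single exchange.

\subsection{Lorentzian Polynomials}

A polynomial with non-negative coefficients is \emph{strongly log-concave} if it and all its partial derivatives, of every order, are zero or log-concave on the positive orthant. This property survives rescaling the variables and fixing some of them at positive values. By Pr\'ekopa's theorem it also survives integrating a variable $t$ against $\ee^{-t}\,dt$ on $(0,\infty)$, an operation which replaces $t^k/k!$ by $1$. The homogeneous strongly log-concave polynomials are exactly the \emph{Lorentzian} polynomials \cite[Theorem 2.30]{BH}.

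\begin{proposition}[Br\"and\'en--Huh {\cite[\S2 and \S3]{BH}}]\label{lor}
The following hold.
\begin{enumerate}
\item The basis generating polynomial $\sum_B z^B$ of a matroid is Lorentzian.
\item Lorentzian polynomials are closed under products, non-negative linear substitutions, and derivatives in non-negative directions.
\item Let $T$ be a degree-preserving linear operator on polynomials of degree at most $2$ in each $z_e$. If $T[\prod_e(z_e+z_e')^2]$ is Lorentzian in $(z,z')$, then $T$ preserves Lorentzian polynomials.
\end{enumerate}
\end{proposition}

\begin{fact}\label{wrank}
Consider a matroid with non-negative weights on a disjoint union $U_0\cup U$. For $S\subseteq U$, let $F(S)$ be the largest weight of an independent subset of $U_0\cup S$. Then both of the following are Lorentzian:
\[
 P_F:=\sum_{S\subseteq U}\ee^{F(S)}z^S\frac{t^{|U\setminus S|}}{|U\setminus S|!},
 \qquad
 P_F^*:=\sum_{S\subseteq U}\ee^{F(S)}z^{U\setminus S}\frac{t^{|S|}}{|S|!}.
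\]
\end{fact}
\begin{proof}
Weighted rank functions are M$^\natural$-concave \cite{Shi}. So $F$ is an M-concave function of the exponent vector $(S,|U\setminus S|)$, and by reflection also of $(U\setminus S,|S|)$. By \cite[Theorem 3.14]{BH}, $\sum_\alpha \ee^{F(\alpha)}z^\alpha/\alpha!$ is Lorentzian for every M-concave $F$.
\end{proof}

\section{Applications of Deterministic Sampling}\label{apps}

Matroid intersection decides whether $W=0$, so we assume $W>0$ and delete the elements of weight zero. We round each $\log\lambda_e$ to a rational $c_e$ with error at most $1/n$. This changes $\log W$ by at most $1$, and from now on $W=\sum_B\ee^{c\cdot B}$. Let $\rho_i$ and $G_i$ refer to $M_i$.

We now define the spin system. Fix integers $K\ge3$ and $m\ge2$, and put $y:=\ee^{-K}$. The set of \emph{prices} is $\Omega:=\{0,\frac Km,\frac{2K}m,\dots,K\}$. We weight prices by
\[
 w(0):=1,\qquad w(K):=y,\qquad w(j):=\frac{y}{m-1}\quad(0<j<K),
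\]
and pairs of prices by $w_2(j,k):=w(j)w(k)+y\cdot\one[j=k=K]$. The prices $0$ and $K$ imitate absence from and presence in a common basis. The prices in between will keep the thresholds stable in \S\ref{ineq}.

\begin{definition}
A \emph{state} is a pair $x=(a,b)\in\Omega^n\times\Omega^n$. For $u\in\R^n$ and $\beta\in[0,1]$, define
\[
 H_u(x):=\rho_1(c+u+a)+\rho_2(-u+b),
\]
\[
 \Lambda(\beta,u):=\log\sum_x \ee^{\beta H_u(x)}\prod_e w_2(a_e,b_e).
\]
Let $\mu_{\beta,u}$ be the probability measure on states proportional to the summand.
\end{definition}

For the exact measure $\mu_{\beta,u}$, the inequality below holds with no error term, by Jensen's inequality. Our main technical result is that a short explicit list of states does nearly as well.

\begin{theorem}[= Theorem \ref{sampling2}]\label{sampling}
For all $K\ge3$ and $\eta>0$ there are $m$ and a deterministic polynomial-time algorithm with the following property. Given $M_1,M_2$ and rational $c,u,\beta$, it outputs a multiset $\cX$ of states such that
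\[
 \Lambda(\beta',u')\ge\Lambda(\beta,u)+\E_{\cX}[\beta'H_{u'}-\beta H_u]-\eta n
\]
for all $\beta'\in[0,1]$ and all $u'\in\R^n$. The size of $\cX$ depends only on $n$, $K$ and $\eta$.
\end{theorem}

\subsection{A Capacity Bound}

We first relate $\Lambda$ to $W$. For $0<\delta\le1$, let $T_e$ be the operator which multiplies by $\delta$ every term of degree $0$ or $2$ in $z_e$. The next lemma is proved by Gurvits' induction.

\begin{lemma}\label{cap}
Let $P$ be Lorentzian of degree at most $2$ in each of $z_1,\dots,z_n$, and let $P_{\one}$ be its coefficient of $z_1\cdots z_n$. Then
\[
 \cpc(T_1\cdots T_nP)\le(1+2\delta)^nP_{\one}.
\]
\end{lemma}
\begin{proof}
The quadratic $\delta z_e^2+2z_ez_e'+\delta z_e'^2$ is a product of non-negative linear forms. So $T_e$ preserves Lorentzian polynomials by Proposition \ref{lor}. Write $T_1\cdots T_{n-1}P=Q_0+Q_1z_n+Q_2z_n^2$, and fix positive values of the other variables. Log-concavity as $z_n\to0$ gives $Q_1^2\ge2Q_0Q_2$. Therefore
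\[
 \inf_{z_n>0}\frac{\delta Q_0+Q_1z_n+\delta Q_2z_n^2}{z_n}=Q_1+2\delta\sqrt{Q_0Q_2}\le(1+2\delta)Q_1.
\]
Since $Q_1=T_1\cdots T_{n-1}(\partial_{z_n}P|_{z_n=0})$, the result follows by induction.
\end{proof}

\begin{proposition}\label{soft}
For every $u$ we have $\Lambda(1,u)\ge Kr+\log W$. Further, let $L:=\lceil2\|c\|_1\rceil+(K+2)n$. Then there is $u^*\in[0,2Ln]^n$ such that
\[
 \Lambda(1,u^*)\le Kr+\log W+17\ee^{-K/2}n+1.
\]
\end{proposition}
\begin{proof}
For a common basis $B$, the state $a=b=KB$ contributes at least $y^r\ee^{c\cdot B+2Kr}$. This gives the lower bound.

For the upper bound put $\delta:=4\ee^{-K/2}\le1$. Since $\sum_jw(j)=1+2y$ and $\sum_jw(j)\ee^j\le3$, we have for $s,t\in\{0,1\}$:
\[
 \sum_{j,k}w_2(j,k)\ee^{sj+tk}\le(1+9y)\,\ee^{K(s+t)/2}\,\delta^{|s-t|}.
\]
Bounding the two maxima in $\ee^{H_u}$ by sums over bases $B_1$ of $M_1$ and $B_2$ of $M_2$ now gives
\[
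 \ee^{\Lambda(1,u)}\le(1+9y)^n\ee^{Kr}Q(u),\qquad
 Q(u):=\sum_{B_1,B_2}\ee^{c\cdot B_1}\delta^{|B_1\triangle B_2|}\ee^{u\cdot(B_1-B_2)}.
\]
The polynomial $P:=(\sum_{B_1}\ee^{c\cdot B_1}z^{B_1})(\sum_{B_2}z^{[n]\setminus B_2})$ is Lorentzian, and $P_{\one}=W$. By Lemma \ref{cap},
\[
 \inf_uQ(u)=\cpc(T_1\cdots T_nP)\le(1+2\delta)^nW.
\]

It remains to bound the size of a near-minimizer. Write $Q(u)=\sum_\gamma q_\gamma\ee^{u\cdot\gamma}$, where $\gamma$ runs over the differences $B_1-B_2$. By the choice of $L$ we have $\sum q_\gamma\le\ee^L\min q_\gamma$. Take $u$ with $Q(u)\le\min(Q(0),\frac32\inf Q)$. Then $u\cdot\gamma\le L$ for all $\gamma$.

Sort the coordinates of $u$ in decreasing order. Let $U_k$ consist of the first $k$ elements, and let $g_k\ge0$ be the gap after the $k$th coordinate. Then $u\cdot\gamma=\sum_{k<n}g_k\,(\gamma\cdot U_k)$. By the greedy algorithm, a single $\gamma^*$ maximizes all of the integers $\gamma\cdot U_k$. These maxima are non-negative, because $\gamma=0$ occurs. Hence $g_k>L$ forces $\gamma^*\cdot U_k=0$.

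Let $u^*$ have the same order as $u$, with gaps $\min(g_k,2L)$ and least coordinate $0$. If $u^*\cdot\gamma\ne u\cdot\gamma$, then $\gamma\cdot U_k\le-1$ at a shortened gap, and so $u^*\cdot\gamma\le L-2L$. Such terms contribute at most $\min q_\gamma\le q_0=W$ in total. Thus $Q(u^*)\le Q(u)+W\le\frac52(1+2\delta)^nW$, and the claim follows.
\end{proof}

\subsection{Common Bases}

\begin{theorem}\label{main}
For every $\eps>0$ there is a deterministic polynomial-time algorithm which computes $\hat W$ with $W\le\hat W\le(1+\eps)^nW$.
\end{theorem}
\begin{proof}
Choose $K$ with $17\ee^{-K/2}\le\eps$ and an integer $k\ge2K/\eps$. We use Theorem \ref{sampling} with $\eta:=\eps/k$.

We first estimate $\Lambda(1,u)$ for a given $u$. For $0\le i\le k$, let $h_i$ be the average of $H_u$ over the multiset computed at $(\frac ik,u)$. Applying the theorem at both ends of an interval gives
\[
 \frac{h_i}k-\eta n\le\Lambda\Big(\frac{i+1}k,u\Big)-\Lambda\Big(\frac ik,u\Big)\le\frac{h_{i+1}}k+\eta n.
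\]
The values of $H_u$ lie in an interval of length $2Kn$, and $\Lambda(0,u)=n\log((1+2y)^2+y)$. So $\hat\Lambda(u):=\Lambda(0,u)+\frac1k\sum_{i<k}h_i$ is within $2\eps n$ of $\Lambda(1,u)$.

We next minimize over $u$. Let $\cX$ be the multiset computed at $(1,u)$, and put
\[
 g(u):=\E_\cX[G_1(c+u+a)-G_2(-u+b)]\in[-1,1]^n.
\]
Greedy bases are subgradients, so the theorem gives
\[
 \Lambda(1,u)\le\Lambda(1,u^*)+g(u)\cdot(u-u^*)+\eta n.
\]
Let $R:=2Ln$ and $u_0:=0$, and let $u_{t+1}$ be the point of $[0,R]^n$ nearest to $u_t-g(u_t)/n$. All of these vectors have denominator $n|\cX|$. We have
\[
 \|u_{t+1}-u^*\|_2^2\le\|u_t-u^*\|_2^2-\tfrac2n\,g(u_t)\cdot(u_t-u^*)+\tfrac1n.
\]
Summing shows that $g(u_t)\cdot(u_t-u^*)\le1$ for some $t<R^2n^2$. By Proposition \ref{soft}, the number $\min_t\hat\Lambda(u_t)-Kr$ is then within $4\eps n+2$ of $\log W$.

Instances with $n=O(1/\eps)$ can be solved by enumeration, so the additive constants are harmless. We finish by decreasing $\eps$, adding the error bound to the estimate, and exponentiating.
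\end{proof}

\subsection{Matroids of Arbitrary Rank}

For a single matroid, the elements which are almost always in or almost always out of a basis can be handled by entropy bounds. We need two known facts. First, a matroid with $N$ bases satisfies
\begin{equation}\label{ent}
 \log N\ge\sum_e\alpha_e\log(1/\alpha_e)
\end{equation}
for every $\alpha$ in its base polytope \cite{AOV}. Second, the base polytope contains a point $\alpha$ for which every set $X=\{e:\alpha_e\le s\}$ is \emph{tight}, meaning that $\alpha\cdot X=\rk X$. This is Fujishige's lexicographically optimal base \cite{Fuj}, and it can be computed in polynomial time by submodular minimization.

\begin{theorem}\label{ptas}
For every $\eps>0$ there is a deterministic polynomial-time algorithm which, given a matroid $M$ with $N$ bases, computes $\hat N$ with $N^{1-\eps}\le\hat N\le N^{1+\eps}$.
\end{theorem}
\begin{proof}
Assume $\eps<1/3$. Take $\alpha$ as above, and put $\bar\alpha_e:=\min(\alpha_e,1-\alpha_e)$. Let $h$ be the sum of the binary entropies of the $\alpha_e$. Applying (\ref{ent}) to $M$ and to its dual $M^*$ gives $h\le2\log N$.

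For $\delta\le\eps$, let $E_-:=\{e:\alpha_e\le\delta\}$ and $E_+:=\{e:\alpha_e\ge1-\delta\}$, and let $E_0$ be the rest. Then $|E_0|\le h/\delta$. Put
\[
 s:=\sum_{e\notin E_0}\bar\alpha_e,\qquad h':=\sum_{e\notin E_0}\bar\alpha_e\log(1/\bar\alpha_e).
\]
As $\delta$ runs through $\eps^{2},\eps^4,\eps^8,\dots$, the quantities $s\log(1/\delta)$ sum to at most $2\sum_e\bar\alpha_e\log(1/\bar\alpha_e)\le2h$. So among the first $\lceil2/\eps\rceil$ values of $\delta$ we can choose one with $s\log(1/\delta)\le\eps h$.

Let $M_0:=M/E_-\setminus E_+$ have $N_0$ bases, and let $M_-:=M|E_-$ and $M_+:=M^*|E_+$. The restriction of $\bar\alpha$ to $E_\pm$ lies in the base polytope of $M_\pm$, and its lower level sets are tight. A basis of $M_-$, a basis of $M_0$ and the complement in $E_+$ of a basis of $M_+$ together form a basis of $M$. So (\ref{ent}) gives
\[
 \log N\ge\log N_0+h'.
\]

For the other direction, let $B$ be a basis of $M$. Then $B\cap E_-$ is independent in $M_-$, and $E_+\setminus B$ is independent in $M_+$. Let $I$ be their union. Tightness of the level sets gives $\sum_{e\in I}\log(1/\bar\alpha_e)\le h'$. Hence the number of possible sets $I$ is at most $\ee^{h'}\prod_{e\notin E_0}(1+\bar\alpha_e)\le\ee^{h'+s}$.

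In $M_0$, the set $B\cap E_0$ has nullity at most $\rk M_-$, and dually it has corank at most $\rk M_+$. So it is within Hamming distance $s$ of a basis of $M_0$. A Hamming ball of radius $s$ has at most $\delta^{-2s}(1+\delta^2)^{|E_0|}$ points. Altogether,
\[
 \log N\le\log N_0+h'+3s\log(1/\delta)+\delta h\le\log N_0+h'+4\eps h.
\]
Theorem \ref{main} gives $\log N_0$ within $\eps\delta|E_0|\le\eps h$. We therefore obtain $\log N$ within $10\eps\log N$, and we finish by decreasing $\eps$.
\end{proof}

For graphs, sparsification lets us measure the error in terms of the vertices.

\begin{corollary}\label{forests}
For every $\eps>0$, the weighted number of forests of a graph with vertex set $V$ can be approximated within a factor $(1+\eps)^{|V|}$ in deterministic polynomial time. The same holds for forests with a given number of edges.
\end{corollary}
\begin{proof}
Let $\lambda$ be the edge weights. By \cite{BSS}, we can compute weights $\lambda'$ supported on $O(|V|/\eps^2)$ edges which preserve every cut within a factor $\ee^{\pm\eps}$. Let $P_k$ be the generating polynomial of forests with $k$ edges. For any direction $v$,
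\[
 \partial_vP_k(z)=\frac12\sum_{I}z^I\sum_{U}v\cdot\partial U.
\]
Here $I$ runs over forests with $k-1$ edges, $U$ runs over the components of $(V,I)$, and $\partial U$ is the cut of $U$. This is non-negative for $z\ge0$ and $v=\ee^\eps\lambda-\lambda'$. Hence $P_k(\lambda')\le\ee^{\eps k}P_k(\lambda)$, and the same holds with $\lambda$ and $\lambda'$ exchanged. Now apply Theorem \ref{main} to the truncations of the graphic matroid on the support of $\lambda'$.
\end{proof}

\section{The Main Inequalities}\label{ineq}

We now construct a randomized sampler for $\mu:=\mu_{\beta,u}$. In this section, $C$ denotes a positive constant which depends only on $K$ and may change from line to line. It is essential that $C$ does not depend on $m$.

We regard a state as an assignment of prices $x_v$ to $2n$ \emph{sites}, with $x_{(e,1)}=a_e$ and $x_{(e,2)}=b_e$. The second index is the \emph{side} of the site, and $\bar v$ denotes the other site of the same element. For $v=(e,1)$, let $\tau_v(x)$ be the point of $[0,K]$ nearest to $t_e(c+u+a)-c_e-u_e$, where the threshold is taken in $M_1$. For $v=(e,2)$ we use $t_e(-u+b)+u_e$ and $M_2$. By Fact \ref{greedy}, the law of $x_v$ given all the other prices is
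\begin{equation}\label{cond}
 \mu_v(j)\ \propto\ w_2(j,x_{\bar v})\exp\big(\beta(j-\tau_v(x))_+\big).
\end{equation}
In particular, $w(j)/C\le\mu_v(j)\le Cw(j)$.

\begin{definition}
Let $\nu=f\mu$ be a probability measure with $f>0$, and let $\nu_v$ denote its conditional laws. Define
\[
 \cI(\nu):=\sum_v\E_\nu\big[D(\nu_v\|\mu_v)+D(\mu_v\|\nu_v)\big].
\]
\end{definition}

Let $x^{v\to j}$ be the state $x$ with $x_v$ replaced by $j$. Expanding the definition gives
\begin{equation}\label{dirichlet}
 \cI(\nu)=\frac12\sum_{x,v,j}\mu(x)\mu_v(j)\,\Phi\big(f(x),f(x^{v\to j})\big).
\end{equation}

\subsection{A Modified Log-Sobolev Inequality}

We will bound $D(\nu\|\mu)$ by $C\,\cI(\nu)$. The idea is to reveal partial information about the state until the two sides become independent. The next two lemmas are of a known kind (see \cite{CGM,AJKPV,CE}), and we prove the versions that we need.

Let $\pi$ be a probability measure on a finite set, and let $(A_i)$ be a finite family of events. Give each index an independent exponential clock of rate $1$. Let $R_t$ be the set of $i$ such that $A_i$ holds and the clock of $i$ has rung by time $t$. The conditional law $\pi^R$ given $R_t=R$ is obtained by conditioning on $\bigcap_{i\in R}A_i$ and reweighting by a factor $\ee^{-t}$ for each other $A_i$ which holds.

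\begin{lemma}\label{reveal}
Let $\nu$ have a positive density with respect to $\pi$. Put $\Delta(t):=\E\,D(\nu^R\|\pi^R)$, where $R=R_t$ is drawn under $\nu$. Then
\[
 \Delta'(t)=-\E\sum_{i\notin R}\Psi\big(\nu^R(A_i),\pi^R(A_i)\big).
\]
\end{lemma}
\begin{proof}
Given $R_{t+s}$, the set $R_t$ is independent of the sample. By the chain rule, $\Delta(t)-\Delta(t+s)$ is therefore the expected relative entropy between the two laws of $R_{t+s}$ given $R_t=R$. These laws give masses $s\nu^R(A_i)+O(s^2)$ and $s\pi^R(A_i)+O(s^2)$ to $R\cup i$. They give mass $O(s^2)$ to larger sets, and their ratio is bounded. Divide by $s$ and let $s\to0$.
\end{proof}

\begin{lemma}\label{slc}
Let $\pi$ be a probability measure of full support on the subsets of a finite set, with strongly log-concave generating polynomial. Let $\nu=f\pi$ be a probability measure with $f>0$.
\begin{enumerate}
\item We have $D(\nu\|\pi)\le\sum_S\pi(S)\sum_{i\in S}\Phi(f(S),f(S\setminus i))$.
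\item If events $A'_e$ are determined by disjoint pairs of coordinates, then $\sum_e(\nu(A'_e)-\pi(A'_e))^2\le16\,D(\nu\|\pi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use Lemma \ref{reveal} with $A_i:=\{i\in S\}$. The generating polynomial of $S\setminus R$ under $\pi^R$ is a rescaled derivative of that of $\pi$, so it is log-concave. Comparing its logarithm with the tangent plane at $\one$ gives
\[
 \log\E_{\pi^R}z^{S\setminus R}\le\sum_{i\notin R}\pi^R(A_i)(z_i-1).
\]
Take $z_i:=\nu^R(A_i)/\pi^R(A_i)$. Then (\ref{var}) shows that the sum in Lemma \ref{reveal} is at most $D(\nu^R\|\pi^R)$. So $\ee^t\Delta(t)$ is nondecreasing.

As $t\to\infty$, we have $\Delta(t)\to0$ and $\ee^t\pi^R(A_i)\to\pi(R\cup i)/\pi(R)$, and similarly for $\nu$. Therefore
\[
 \Delta(0)\le\lim_{t\to\infty}\ee^t\Delta(t)=\lim_{t\to\infty}-\ee^t\Delta'(t)=\sum_R\sum_{i\notin R}\pi(R\cup i)\,\Psi(f(R\cup i),f(R)).
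\]
Since $\Psi\le\Phi$, this proves (1).

For (2) we use Herbst's argument. Let $F:=\sum_ed_e\one_{A'_e}$ with $|d_e|\le1$, and let $\psi(s):=\log\E_\pi\ee^{sF}$. Apply (1) to $f\propto\ee^{sF}$, and use $t(1-\ee^{-t})\le2t^2$ for $|t|\le1$. This gives $s\psi'(s)-\psi(s)\le4s^2\|d\|_2^2$ for $0<s\le1$. Integrating $(\psi(s)/s)'$ yields $\psi(1)\le\E_\pi F+4\|d\|_2^2$. Now apply (\ref{var}) with $d_e:=(\nu(A'_e)-\pi(A'_e))/8$.
\end{proof}

\begin{theorem}\label{lsi}
For every probability measure $\nu=f\mu$ with $f>0$, we have $D(\nu\|\mu)\le C\,\cI(\nu)$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{reveal} to $\mu$ and the events $A_e:=\{a_e=b_e=K\}$, for times $t\le t_0:=\log(1+1/y)$. Under $\mu^R$, both prices of each $e\in R$ are fixed at $K$. For every other element, the weight $w_2$ is replaced by
\[
 w(j)w(k)+\gamma\cdot\one[j=k=K],\qquad\gamma:=\ee^{-t}(y^2+y)-y^2\in[0,y].
\]
Note that $\gamma=0$ at time $t_0$.

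\emph{Step 1: lifting to subsets.} For each site of an element $e\notin R$ and each price $j>0$, create a \emph{private copy} of $e$ with price $j$ and activity $w(j)/\sum_{k<j}w(k)$. Also create one \emph{shared copy}, which belongs to both sites of $e$, with price $K$ and activity $\zeta:=\gamma/(1+2y)^2$. A set $S$ of copies determines a state $x(S)$. Each of these sites takes the highest price among its copies in $S$, or $0$ if there is none.

Give $S$ probability proportional to $\ee^{\beta H_u(x(S))}$ times the product of its activities. By telescoping, the sets of private copies at one site with highest price $j$ have total activity $w(j)$. It follows that $x(S)$ has law $\mu^R$. We lift $\nu^R$ by keeping its density.

Now add the copies on side $i$ to $M_i$ as parallel elements. Give every element and every copy its weight in $\beta H_u$, including its price, plus a large constant. Then $\beta H_u(x(S))=F_1(S)+F_2(S)+\mathrm{const}$, where $F_i$ is a function of the copies on side $i$ of the kind in Fact \ref{wrank}.

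\emph{Step 2: a fixed fraction of the entropy remains at time $t_0$.} Consider the Lorentzian polynomial $P_{F_1}(z,t_1)P^*_{F_2}(z',t_2)$. For each shared copy $s$, apply $\zeta\partial_{z_s}+\partial_{z'_s}$ and then set $z_s=z_s'=0$. This keeps exactly the terms in which $s$ is present on both sides or absent on both sides, and the result is Lorentzian.

Next multiply each remaining variable $z$ by its activity, and divide each remaining variable $z'$ by its activity. Set the variables with price less than $K$ equal to $1$, and integrate out $t_1$ and $t_2$. We obtain a strongly log-concave polynomial. Up to a constant, it generates the following random set: the private copies of price $K$ which are present on side $1$, together with those which are absent on side $2$.

Let $A'_e$ be the event that both private copies of $e$ with price $K$ are present. Given the state, $A_e'$ has probability $\vartheta\one_{A_e}$ under both lifted measures, where
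\[
 \vartheta=\frac{(1+\zeta)y^2}{y^2+\gamma}\ge\frac y2.
\]
Passing to a marginal does not increase relative entropy. So Lemma \ref{slc}(2) gives
\[
 \sum_{e\notin R}\big(\nu^R(A_e)-\mu^R(A_e)\big)^2\le64y^{-2}D(\nu^R\|\mu^R).
\]
Since $H_u$ is nondecreasing in the prices, $\mu^R(A_e)\ge y^2/2$. Lemma \ref{reveal} now gives $-\Delta'\le C\Delta$ on $[0,t_0]$. Hence $D(\nu\|\mu)=\Delta(0)\le C\Delta(t_0)$.

\emph{Step 3: the bound at time $t_0$.} The shared copies now have activity zero, and we discard them. The generating polynomial of $S$ is obtained from $P_{F_1}P_{F_2}$ by rescaling and integration. So Lemma \ref{slc}(1) applies to $S$.

Removing a copy changes the state only if it is the highest copy present at its site $v$. Given the state, the new price is then $j<x_v$ with probability $w(j)/\sum_{k<x_v}w(k)\le w(j)$. Therefore
\[
 (\E_{\mu^R}f)\,D(\nu^R\|\mu^R)\le\sum_{x,v,j}\mu^R(x)\,w(j)\,\Phi\big(f(x),f(x^{v\to j})\big).
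\]
Average over $R$ drawn under $\mu$. The left side becomes $\Delta(t_0)$. The right side becomes at most $C\,\cI(\nu)$, by (\ref{dirichlet}) and $w(j)\le C\mu_v(j)$.
\end{proof}

\subsection{Stability of Thresholds}

We would like to update a constant fraction of the sites at once. This requires that such an update moves most thresholds very little. That can fail for a particular state, but we now show that it holds on average.

For a set $A$ of sites, let $x^-$ and $x^+$ be obtained from $x$ by setting all prices in $A$ to $0$ and to $K$ respectively. Put
\[
 J_v(x,A):=[\tau_v(x^-),\tau_v(x^+)].
\]
This interval contains $\tau_v(x')$ for every state $x'$ which agrees with $x$ outside $A$. It depends neither on $x_v$ nor on whether $v\in A$. We write $|J_v|$ for its length.

\begin{lemma}\label{stable}
Let $0<\theta\le1/2$. Let $x$ have a law $\nu$ of full support, and let $A$ be independent of $x$ with $\E|A|\le4\theta n$. Then
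\[
 \sum_v\E|J_v(x,A)|\le C\Big(\frac{\cI(\nu)+n}{\log(1/\theta)}+\frac nm\Big).
\]
\end{lemma}
\begin{proof}
Let $J_v^\circ$ be the interior of $J_v$. If $v\notin A$ and $x_v\in J_v^\circ$, then the greedy algorithm on the side of $v$ selects its element at $x^-$ and rejects it at $x^+$. By Fact \ref{greedy}(4), this happens for at most $2|A|$ sites. So $\sum_v\E\,\nu_v(J_v^\circ)\le3\E|A|\le12\theta n$.

By (\ref{var}),
\[
 \log(1/\theta)\,\mu_v(J_v^\circ)\le D(\mu_v\|\nu_v)+\nu_v(J_v^\circ)/\theta.
\]
Every price has $\mu_v$-probability at least $1/(Cm)$, so $|J_v|\le C\mu_v(J_v^\circ)+K/m$. Sum over $v$ and take expectations.
\end{proof}

\subsection{From Inequalities to a Sampler}

The sampler has three further parameters: a number of rounds $T$, and two powers of two, $1/\theta$ and $q$. A \emph{dither} is a uniformly random element of $\frac K{mq}\{0,1,\dots,q-1\}$. Dithers play no role in this section, but we will need them in \S\ref{derand} to control ties.

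The initial prices are independent, each with a law within a factor $2$ of $w/(1+2y)$. A round consists of the following steps.
\begin{enumerate}
\item Give each site an independent uniform colour from a set of $1/\theta$ colours.
\item For each side, each colour and each $j\in\Omega$, take the current prices on that side and temporarily overwrite those of that colour by $j$. Add a fresh independent dither to every coordinate, add $c+u$ or $-u$ according to the side, and run the greedy algorithm.
\item Let $\hat\tau_v$ be the least $j$ for which the element of $v$ was selected in the run for its own side and colour. Let $\hat\tau_v:=K$ if there is no such $j$.
\item Independently with probability $\theta$, redraw each $x_v$ from a law $\hat\mu_v$. This law is (\ref{cond}) with $\hat\tau_v$ in place of $\tau_v(x)$, with its probabilities rounded to dyadic rationals within a factor $1\pm1/m$.
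\end{enumerate}
The number of random bits used for each element is bounded in terms of the parameters.

\begin{theorem}\label{sampler}
For all $K\ge3$ and $\eta>0$ there are $m,\theta,T$ such that the following holds for every $q$. Stop the sampler after a uniformly random number of rounds in $\{0,\dots,T-1\}$. The resulting state can be coupled, at expected Hamming distance at most $\eta n$, with a sample from a law $\nu$ satisfying $D(\nu\|\mu)\le\eta n$.
\end{theorem}
\begin{proof}
We interpolate in continuous time, as Vempala and Wibisono \cite{VW} do for Langevin dynamics. Put $h:=-\log(1-\theta)$, and let round $k$ occupy the interval $[kh,(k+1)h)$. The laws $\hat\mu_v$ are computed at its start. Each site has a Poisson clock of rate $1$, and redraws its price from $\hat\mu_v$ whenever the clock rings. At the times $kh$ this process has the law of the sampler.

Let $x_t$ be the state at time $t$, with law $\nu_t=f_t\mu$. Write $\nu_v$ for the conditional laws of $\nu_t$, and put $g_v:=\nu_v/\mu_v$. Both are evaluated at $x_t$. Since $f_t(x^{v\to j})/f_t(x)=g_v(j)/g_v(x_v)$, differentiation gives
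\[
 \frac d{dt}D(\nu_t\|\mu)=\sum_v\E\big[\E_{\hat\mu_v}\log g_v-D(\nu_v\|\mu_v)\big].
\]
Both $\hat\mu_v$ and $\mu_v$ are within a factor $C$ of $w$. So $\hat\mu_v=\kappa\mu_v+(1-\kappa)\mu_v'$ for a probability measure $\mu_v'$, where $\kappa\in(0,\frac12]$ depends only on $K$. By (\ref{var}),
\[
 \E_{\hat\mu_v}\log g_v\le-\kappa D(\mu_v\|\nu_v)+D(\mu_v'\|\mu_v).
\]
The last term is at most $4\max_j|\hat\mu_v(j)/\mu_v(j)-1|^2$. This is always at most $C$. If $\bar v$ has not rung in the current round, then by (\ref{cond}) it is at most $C(|\hat\tau_v-\tau_v(x_t)|+1/m)$. Hence
\[
 \frac d{dt}D(\nu_t\|\mu)\le-\kappa\,\cI(\nu_t)+C\sum_v\E|\hat\tau_v-\tau_v(x_t)|+Cn\Big(\theta+\frac1m\Big).
\]

Let $s:=(t-h)_+$. Let $A_v$ consist of the sites which ring in $(s,t]$ or have the colour of $v$ in the current round. Both $x_t$ and the overwritten states used to compute $\hat\tau_v$ agree with $x_s$ outside $A_v$. Dithers are smaller than $K/m$, so Fact \ref{greedy} gives
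\[
 |\hat\tau_v-\tau_v(x_t)|\le|J_v(x_s,A_v)|+2K/m.
\]
The set $A_v$ is independent of $x_s$. It contains each site other than $v$ independently, with a probability which is at most $2\theta$ and is the same for all $v$. So in the expectations we may replace every $A_v$ by one random set $A$ with $\E|A|\le4\theta n$. Lemma \ref{stable} then gives
\[
 \frac d{dt}D(\nu_t\|\mu)\le-\kappa\,\cI(\nu_t)+C\Big(\frac{\cI(\nu_{(t-h)_+})+n}{\log(1/\theta)}+\frac nm\Big).
\]

At time $0$ we have $D(\nu_0\|\mu)\le Cn$ and $\cI(\nu_0)\le Cn$. Integrate over $[0,Th]$. For small $\theta$ the delayed term is absorbed by the first term, and we obtain
\[
 \frac1{Th}\int_0^{Th}\cI(\nu_t)\,dt\le Cn\Big(\frac1{Th}+\frac1{\log(1/\theta)}+\frac1m\Big).
\]
Let $\nu$ be the average of $\nu_t$ over this interval. By convexity and Theorem \ref{lsi}, a bound of the same form holds for $D(\nu\|\mu)$. Finally, the expected Hamming distance from $x_t$ to the state at the start of its round is at most $2\theta n$. It remains to take $m$ large, $\theta$ small, and then $T$ large.
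\end{proof}

\section{Derandomizing the Greedy Algorithm}\label{derand}

The sampler calls the greedy algorithm at most $2T(m+1)/\theta$ times, and all of its other operations treat each element separately. In this section we show that these two properties allow us to remove the randomness. We begin with the optimal value of a single greedy computation.

\begin{definition}
A map $\phi:\{0,1\}^N\to[-\ell,\ell]^n$ is \emph{$\ell$-local} if each coordinate depends on at most $\ell$ bits and each bit affects at most $\ell$ coordinates. A distribution on $\{0,1\}^N$ is \emph{$(\ell,\xi)$-fooling} if it gives $\rho(u+\phi)$ the same expectation as the uniform distribution, up to $\xi n$. This is required for every matroid on $[n]$, every $u\in\R^n$ and every $\ell$-local $\phi$.
\end{definition}

\begin{proposition}\label{prg}
For fixed $\ell\ge1$ and $\xi>0$, an $(\ell,\xi)$-fooling multiset can be constructed deterministically in time polynomial in $N$.
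\end{proposition}
\begin{proof}
Let $\sigma,\gamma>0$ be small constants. In this proof $C'$ depends only on $\ell$ and $\sigma$.

\emph{Step 1: second derivatives.} Let $\tilde\rho$ be the convolution of $\rho$ with the probability density proportional to $\prod_e1/\cosh(p_e/\sigma)$. Then $\tilde\rho$ is smooth, and $|\tilde\rho-\rho|\le2\sigma n$. By Fact \ref{greedy}(1), the distribution $\partial_e\partial_f\rho$ is a non-negative measure for $e=f$ and a non-positive measure for $e\ne f$. Also $\sum_f\partial_e\partial_f\rho=0$ and $0\le\partial_e\rho\le1$. The logarithm of the density has partial derivatives bounded by $1/\sigma$. It follows that $\partial_e^2\tilde\rho\le1/\sigma$, and that for all $p,d\in\R^n$:
\begin{equation}\label{hess}
 \sum_{e,f}|\partial_e\partial_f\tilde\rho(p)|\le\frac{2n}\sigma,\qquad
 |\partial_e\partial_f\tilde\rho(p+d)|\le\ee^{\|d\|_1/\sigma}|\partial_e\partial_f\tilde\rho(p)|.
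\end{equation}

Let $F(\omega):=\tilde\rho(u+\phi(\omega))$. Fix $\omega$, and put $p:=u+\phi(\omega)$. Flipping bit $i$ adds to $p$ a vector $d_i$ with $\|d_i\|_1\le2\ell^2$. At most $\ell^2n$ pairs of bits affect a common coordinate, and for these the mixed second difference of $F$ has absolute value at most $4\ell^2$. For any other pair $i,j$, the mixed second difference equals, up to sign,
\[
 \int_0^1\!\!\int_0^1 d_i^{\top}\,\nabla^2\tilde\rho(p+sd_i+td_j)\,d_j\,ds\,dt.
\]
Each entry of the Hessian appears for at most $\ell^2$ pairs $(i,j)$. By (\ref{hess}), the absolute values of all mixed second differences at $\omega$ therefore sum to at most $C'n$.

Extend $F$ multilinearly to $[0,1]^N$. Fix a smooth $\psi:\R\to[0,1]$ which equals $0$ below $-\sigma$ and $1$ above $\sigma$. Put $\Gamma(Y):=F(\psi(Y_1),\dots,\psi(Y_N))$. Averaging the previous bound over $\omega$ gives $\sum_{i\ne j}|\partial_i\partial_j\Gamma|\le C'n$ everywhere.

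\emph{Step 2: Gaussian comparison.} Let $k:=\lceil2\gamma^{-2}\log(4N)\rceil$. Choose $v_1,\dots,v_N\in\{\pm1\}^k$ with $|v_i\cdot v_j|\le\gamma k$ for $i\ne j$. By Hoeffding's inequality, each chosen vector rules out at most a $1/(2N)$ fraction of the cube. So the vectors can be found one at a time by exhaustive search.

Let $g$ be a standard Gaussian vector in $\R^k$, and put $Y_i:=v_i\cdot g/\sqrt k$. Let $Y^0$ be an independent standard Gaussian vector in $\R^N$. For $Y^t:=\sqrt t\,Y+\sqrt{1-t}\,Y^0$, Gaussian integration by parts gives
\[
 \frac d{dt}\E\,\Gamma(Y^t)=\frac12\sum_{i\ne j}\frac{v_i\cdot v_j}k\,\E\,\partial_i\partial_j\Gamma(Y^t).
\]
Hence $|\E\,\Gamma(Y)-\E\,\Gamma(Y^0)|\le C'\gamma n$.

\emph{Step 3: discretization.} Cut $\R$ into $Q$ intervals of equal Gaussian measure. Round each coordinate of $g$ to a rational which depends only on its interval, symmetrically about $0$, and call the result $\tilde g$. For a suitable $Q=Q(\sigma)$, the rounding errors are independent, centred, and of variance at most $\sigma^3$. Our multiset consists of the $Q^k$ seeds given by
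\[
 \omega_i:=\one[v_i\cdot\tilde g>0].
\]
If $\omega_i\ne\psi(Y_i)$, then $|Y_i|\le\sigma$ or $|v_i\cdot(g-\tilde g)|\ge\sigma\sqrt k$. This has probability at most $2\sigma$. At most $\ell n$ bits affect $F$, each by at most $2\ell^2$. So $|\E F(\omega)-\E\,\Gamma(Y)|\le4\ell^3\sigma n$. In the same way, the signs of $Y^0$ show that $\E\,\Gamma(Y^0)$ is within $4\ell^3\sigma n$ of the uniform average of $F$.

The total error is at most $(12\ell^3\sigma+C'\gamma)n$. We choose first $\sigma$ and then $\gamma$ to make this at most $\xi n$. Since $k=O(\log N)$, the running time is polynomial.
\end{proof}

To iterate, we must control the greedy basis itself and not only its value. Recall that the \emph{influence} of a bit on a Boolean function is the probability, for a uniform input, that flipping the bit changes the value. We use Friedgut's theorem in the form given by its proof (see \cite[\S9.6]{OD}).

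\begin{theorem}[Friedgut \cite{Fri}]\label{junta}
For all $I,\eps>0$ there is $\tau>0$ with the following property. If the influences of a Boolean function sum to at most $I$, then it agrees on all but an $\eps$ fraction of inputs with a Boolean function of the bits of influence at least $\tau$.
\end{theorem}

This approximation is for uniform seeds, and our seeds may be an exponentially small fraction of the cube. Convexity of $\rho$ lets us transfer the approximation to them.

\begin{lemma}\label{onestep}
For all $\ell\ge1$ and $K,m,q$ there are $\ell'$ and $\xi>0$ such that the following holds. Let $N\le\ell n$. Let $d$ be a vector of $n$ dithers, read from disjoint blocks of $\log_2q$ bits, and let $\phi$ be an $\ell$-local map which does not depend on those bits. Put $B:=G(u+\phi+d)$, for any matroid and any $u$. Then there is an $\ell'$-local map $\hat B$ with values in $\{0,1\}^n$ such that
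\[
 \E\|B-\hat B\|_1\le4n/q
\]
under the uniform distribution and under every $(\ell',\xi)$-fooling distribution. Further, $\hat B$ uses only bits on which $\phi$ or $d$ depends.
\end{lemma}
\begin{proof}
By Fact \ref{greedy}(4), the influences of any one bit on the coordinates $B_e$ sum to at most $2\ell$. So all but $n/q$ of the coordinates have total influence at most $I:=2\ell^2q$. For these, let $\hat B_e$ be given by Theorem \ref{junta} with $\eps=1/q$. For the others, put $\hat B_e:=0$. Each $\hat B_e$ depends on at most $I/\tau$ bits, and each bit affects at most $2\ell/\tau$ coordinates. Under the uniform distribution, $\E\|B-\hat B\|_1\le2n/q$.

Now perturb the weights against $\hat B$. Put $\delta:=K/(5mq)$ and
\[
 p:=u+\phi+d,\qquad p':=p+\delta(\one-2\hat B),\qquad B':=G(p'),
\]
\[
 \Theta:=\frac{\rho(p')-\rho(p)}\delta+\|\hat B\|_1.
\]
For any set $X$ we have $(\one-2\hat B)\cdot X+\|\hat B\|_1=\|X-\hat B\|_1$. Since $B$ and $B'$ are subgradients at $p$ and $p'$, every seed satisfies
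\[
 \|B-\hat B\|_1\le\Theta\le\|B'-\hat B\|_1.
\]

If $B_e\ne B_e'$, then $|p_e-t_e(p)|\le2\delta$. Given all the other bits, at most one of the $q$ values of $d_e$ satisfies this. So under the uniform distribution $\E\|B-B'\|_1\le n/q$, and hence $\E\,\Theta\le3n/q$.

The maps $p-u$, $p'-u$ and $\hat B$ are all $\ell'$-local for a suitable $\ell'$. Also $\|\hat B\|_1$ is the value of $\rho(\hat B)$ for the free matroid. So an $(\ell',\xi)$-fooling distribution changes $\E\,\Theta$ by at most $(2/\delta+1)\xi n$. For small $\xi$ this is at most $n/q$.
\end{proof}

With this we can complete the proof of the sampling theorem.

\begin{theorem}\label{sampling2}
For all $K\ge3$ and $\eta>0$ there are $m$ and a deterministic polynomial-time algorithm which outputs a multiset $\cX$ of states, of size depending only on $n,K,\eta$, such that
\[
 \Lambda(\beta',u')\ge\Lambda(\beta,u)+\E_{\cX}[\beta'H_{u'}-\beta H_u]-\eta n
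\]
for all $\beta'\in[0,1]$ and $u'\in\R^n$.
\end{theorem}
\begin{proof}
Put $\eta_0:=\eta/(2K+5)$. Take $m,\theta,T$ and $\nu$ from Theorem \ref{sampler}, applied with $\eta_0$. The sampler makes at most $s:=2T(m+1)/\theta$ greedy calls, and this number does not depend on $q$. Choose $q\ge8K3^s/\eta_0$. The seed then has a bounded number of bits for each element.

The output of call $i$ has the form $B^i=G(u^i+\phi^i+d^i)$, for one of the two matroids. Here $u^i$ is fixed and $d^i$ is a fresh vector of dithers. Each price $\phi^i_e$ is a function of $B^1_e,\dots,B^{i-1}_e$ and of those bits of $e$ which are not used for dithers. The prices after each round are functions of the same kind.

We construct local maps $\hat B^1,\hat B^2,\dots$ in turn. Let $\hat\phi^i$ be obtained from $\phi^i$ by substituting $\hat B^j$ for $B^j$, for all $j<i$. This is a local map which does not use the bits of $d^i$. Let $\hat B^i$ be given by Lemma \ref{onestep} for $G(u^i+\hat\phi^i+d^i)$. There are at most $s$ steps, so one pair of constants $(\ell,\xi)$, depending only on $K$ and $\eta$, serves for all of them.

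Under the uniform distribution and under any $(\ell,\xi)$-fooling distribution, Fact \ref{greedy}(4) now gives
\[
 \E\|B^i-\hat B^i\|_1\le\frac{4n}q+2\sum_{j<i}\E\|B^j-\hat B^j\|_1.
\]
So these errors sum to at most $2\cdot3^sn/q\le\eta_0n/(4K)$. After any round, the prices on either side therefore differ from a fixed local map in at most this many coordinates on average, under both distributions. We may assume that this map is $\ell$-local and that $\xi\le\eta_0/2$. Then for every $u'$, each of the two terms of $H_{u'}$ has the same expectation under the two distributions, up to $\eta_0n$.

Run the sampler on all the seeds given by Proposition \ref{prg}. Let $\cX$ consist of the states after $0,1,\dots,T-1$ rounds. (The maps $\hat B^i$ appear only in the analysis.) Using the coupling of Theorem \ref{sampler}, we get
\[
 |\E_\cX H_{u'}-\E_\nu H_{u'}|\le(K+2)\eta_0n\qquad\text{for all }u'.
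\]
Finally, put $F:=\beta'H_{u'}-\beta H_u$. By (\ref{var}),
\[
 \Lambda(\beta',u')-\Lambda(\beta,u)=\log\E_\mu\ee^F\ge\E_\nu F-\eta_0n\ge\E_\cX F-(2K+5)\eta_0n.
\]
This is the desired inequality.
\end{proof}

\section{Concluding Remarks}

We have shown that the infimum of the constants $C$ for which common bases can be counted within $C^n$ in deterministic polynomial time is $1$. Three questions remain.

The first concerns the rank. We have not obtained the factor $(1+\eps)^r$ in general. In particular, Theorem \ref{main} recovers the result of \cite{DJ} only for matrices with $O(r)$ nonzero entries. Can $n$ be replaced by $r$ for all pairs of matroids? The proof of Corollary \ref{forests} suggests looking for a deterministic way to sparsify the ground set.

The second concerns the running time. We apply Friedgut's theorem once for each greedy call, so the degree of our polynomial grows like a tower of exponentials as $\eps\to0$. Is there a single polynomial-time algorithm with ratio $\ee^{o(n)}$? How close can one come to the bound of Theorem \ref{abf}?

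The third concerns the class of polynomials. Lemma \ref{cap} holds for all Lorentzian polynomials, whereas the sampler and its derandomization use the greedy algorithm throughout. Is a $(1+\eps)^n$-approximation of $P(\one)$ possible for an arbitrary multiaffine Lorentzian polynomial $P$, given an oracle for its coefficients and a point of its support?

\end{document}
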